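\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{subsection}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}

\newcommand{\F}{\mathbf F}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\PP}{\mathbf P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\m}{\mathfrak m}
\newcommand{\dd}{\mathfrak d}
\newcommand{\Zpbar}{\overline{\Z}_p}
\newcommand{\Qpbar}{\overline{\Q}_p}
\newcommand{\Fpbar}{\overline{\F}_p}
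\newcommand{\rhobar}{\overline{\rho}}
\newcommand{\eps}{\varepsilon}
\newcommand{\epsbar}{\overline{\varepsilon}}
\newcommand{\Rbar}{\overline{R}}
\newcommand{\tA}{\widetilde{A}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\BT}{\mathrm{BT}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\len}{len}

\title[Prescribed lifts without the Taylor--Wiles hypothesis]{Prescribed lifts without the Taylor--Wiles hypothesis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $p$ be any prime, $F$ a totally real field, and $\rhobar:\Gal_F\to\GL_2(\Fpbar)$ any irreducible totally odd representation. We prove that $\rhobar$ has a lift on prescribed components of the local deformation rings, potentially semistable of any regular weight, if and only if it has one modulo $w\m_{\Zpbar}$. Here $w$ is an explicit power of $p$, equal to $1$ exactly when $H^0(F,(\ad^0\rhobar)^*(1))=0$. A lift always exists if one arbitrary finite place away from $p$ is left unconstrained. The global deformation ring is finite in every case.
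\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
\refstepcounter{subsection}

Fix a prime $p$, a totally real field $F$, and a finite set $\Sigma$ of finite places of $F$ that includes those above $p$. Let $\cO$ be the integer ring of a $p$-adic field, $\F$ its residue field, and
\[
\rhobar:\Gal_{F,\Sigma}\to\GL_2(\F)
\]
an absolutely irreducible, totally odd representation. A global deformation problem $\cS$ specifies a totally odd determinant $\psi$ and, at each $v\in\Sigma$, some irreducible components of a local lifting ring. When $v|p$ this is a potentially semistable ring of regular weight. The resulting global deformation ring is denoted $R_\cS$; see Definition~\ref{defn:problem}.

Emerton, Gee, Pan and Zhu \cite[Thm.~4.2.1]{EGPZ} prove that $R_\cS$ is finite over $\cO$ and of positive rank under three further assumptions: $\rhobar|_{\Gal_{F(\zeta_p)}}$ is absolutely irreducible, $\rhobar$ has non-solvable image if $p=2$, and $\rhobar$ is not ``exceptional'' if $p=5$. They point out that the assumptions cannot simply be deleted, and that ideally they would be replaced by a cohomological vanishing condition \cite[Rem.~1.1.5]{EGPZ}. We prove such a statement, and we also determine when lifts exist if the cohomological condition fails.

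The answer involves one integer. Let $w$ be the largest value of $\#\mu_{p^\infty}(L)$, as $L$ runs over the quadratic extensions of $F$ from which $\rhobar\otimes\Fpbar$ is induced, and put $w=1$ if there are none. Write $\m$ for the maximal ideal of $\Zpbar$. A lift of type $\cS$ \emph{modulo} an ideal of $\Zpbar$ is a lift to the quotient ring whose local restrictions are reductions of $\Zpbar$-points of the chosen components (Definition~\ref{defn:approx}).

\begin{thm}[Theorem~\ref{thm:main}]\label{thm:intro}
Let $\rhobar$ be absolutely irreducible, and let $\rhobar$ and $\psi$ be totally odd. The following hold for every $p$ and every $\cS$.
\begin{enumerate}
\item $R_\cS$ is a finite $\cO$-algebra.
\item $\rhobar$ has a characteristic-zero lift of type $\cS$ if and only if it has a lift of type $\cS$ modulo $w\m$. In particular, such a lift always exists when $w=1$, that is, when $H^0(\Gal_F,(\ad^0\rhobar)^*(1))=0$.
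\item For any finite place $v_0\nmid p$, there is a characteristic-zero lift of determinant $\psi$ which is unramified outside $\Sigma\cup\{v_0\}$ and lies on the prescribed components at every place of $\Sigma\smallsetminus\{v_0\}$.
\end{enumerate}
\end{thm}

Thus any obstruction to realising the local components globally is already visible modulo $w\m$, and it disappears once a single place is released.

\begin{rem}
For odd $p$ we have $w=1$ unless $[F(\zeta_p):F]=2$ and $\rhobar$ is induced from $F(\zeta_p)$. So if $[F(\zeta_p):F]>2$, for instance if $p\ge5$ is unramified in $F$, the conclusion of \cite{EGPZ} holds for all irreducible totally odd $\rhobar$. It also holds in the exceptional case at $5$, which removes that case from \cite[Thm.~1.6]{Luo}; see \cite[Rem.~3.3]{Luo}. For $p=2$ we have $w>1$ exactly when $\rhobar$ is dihedral.
\end{rem}

Like \cite{EGPZ}, we follow Khare--Wintenberger \cite{KW} in combining the inequality $\dim R_\cS\ge1$ with the finiteness of $R_\cS$. Both require a new argument.

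When $w>1$, the usual presentation of $R_\cS$ has one relation too many. If $R_\cS$ is Artinian, the relations are therefore parameters, and a theorem of Ratliff puts the coefficients of all their syzygies in the integral closure of the ideal they generate. We show that this is incompatible with the obstruction theory at a lift modulo $w\m$. No Cohen--Macaulay property of the local rings is needed.

For finiteness, we must exclude deformations $\rho$ over $k[[t]]$, with $k$ finite, that have infinite image. The comparison of special fibres in \cite{EGPZ} shows that $\rho$ is potentially Barsotti--Tate. Over an extension of $F$, we realise $\rho\bmod t^N$ as the $p$-torsion of a modular abelian variety with good reduction everywhere. We join the local representations of this abelian variety to those of $\rho$ by two irreducible families. A further base change makes both families constant modulo $t^N$ at the places above $p$. Hensel's lemma then lifts them to a patched deformation space, and this places $\rho$ in the support of a patched module, which is impossible. The argument works because the precision $N$ that Hensel's lemma requires is not affected by the base changes.

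\begin{rem}
The idea of combining a high congruence to a Hilbert--Blumenthal abelian variety with Hensel's lemma, using constants that are stable under base change, is due to Thorne \cite{Tho26}. He applies it to potentially crystalline ordinary representations of weight two in characteristic zero. What we add is the passage to characteristic $p$, the contraction of local families by base change, and the construction of approximations with good reduction everywhere.

Patching at points of characteristic $p$ goes back to Skinner--Wiles (see \cite{SW}), and Proposition~\ref{prop:TW} is in the spirit of Newton--Thorne \cite{NT}. Our use of twists and Kummer extensions adapts the treatment of $p=2$ in \cite{KW,Kis2}. Earlier modularity theorems outside the Taylor--Wiles setting, under ordinarity or other extra assumptions, include \cite{SW,All,Tho16,KT,DT}. Crystalline lifts of modular $\rhobar$, including ``badly dihedral'' ones, are studied in \cite{DR}.
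\end{rem}

\begin{rem}
In part (2), the ideal $w\m$ cannot be replaced by $w\Zpbar$. Here are two examples over $\Q$, with $\eps$ the cyclotomic character. They are not used later.

The first is Serre's example, with $p=w=3$ and $\Sigma=\{3,13\}$. Let $\rhobar$ be the faithful representation to $\GL_2(\F_3)$ of the Galois group over $\Q$ of the Hilbert class field of $\Q(\sqrt{-39})$. Let $\phi$ be the quadratic character of conductor $13$, and put $\psi=\eps\phi$. At each $v\in\Sigma$ there is a lift $\mu_v\oplus\mu_v\psi$ over $\Z_3$, with $\mu_v$ unramified and $\mu_v^2=1$. Prescribe a component through it, crystalline if $v=3$. Then $\rhobar$ itself is a lift of type $\cS$ modulo $3$. A lift in characteristic zero would be ordinary at $3$, hence modular \cite{SW,Tho26}, whereas $S_2(13,\phi)=0$.

For $p=w=2$, take $\rhobar=X_0(11)[2]$ and $\psi=\eps$. Prescribe the Barsotti--Tate condition at $2$, and at $11$ the Steinberg component twisted by the unramified quadratic character. Again there are local lifts over $\Z_2$, so $\rhobar$ is a lift of type $\cS$ modulo $2$. By \cite{OAI}, a lift in characteristic zero would come from $X_0(11)$, but this curve has split reduction at $11$.
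\end{rem}

\begin{rem}
We do not treat reducible $\rhobar$ or groups other than $\GL_2$, and we do not prove that our lifts are potentially modular.
\end{rem}

\section{Deformation rings}

\subsection{Definitions}
Let $\varpi$ be a uniformizer of $\cO$. We enlarge $\cO$ whenever convenient. The cyclotomic character $\eps$ has Hodge--Tate weight $-1$, and $\len$ denotes length. Fix $\rhobar$ as in the introduction, and a totally odd de Rham character $\psi:\Gal_{F,\Sigma}\to\cO^\times$ lifting $\det\rhobar$. For each place $v$, let $R_v^\psi$ be the universal ring for liftings of $\rhobar|_{\Gal_{F_v}}$ with determinant $\psi$.

\begin{defn}[{\cite[Defn.~2.1.2]{EGPZ}}]\label{defn:problem}
A \emph{global deformation problem} is a tuple $\cS=(\psi,\Sigma,\{\Rbar_v\}_{v\in\Sigma})$, in which $\Rbar_v$ is the reduced $\cO$-flat quotient of $R_v^\psi$ attached to a non-empty set of irreducible components of
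\begin{itemize}
\item $R_v^\psi[1/p]$, if $v\nmid p$;
\item $R_v^{\lambda_v,E_v,\psi}[1/p]$, if $v|p$. This is Kisin's ring \cite{KisPst} for liftings of a regular Hodge type $\lambda_v$ that are semistable over a finite extension $E_v/F_v$.
\end{itemize}
The ring $R_\cS$ represents deformations of $\rhobar$ to $\Gal_{F,\Sigma}$ of determinant $\psi$ that satisfy these conditions. Its $\Zpbar$-points are the \emph{lifts of type $\cS$}. For a finite place $v_0\nmid p$, define $R_\cS^{v_0}$ in the same way, using $\Gal_{F,\Sigma\cup\{v_0\}}$ and imposing no condition at $v_0$.
\end{defn}

For real $v$, put $\Rbar_v=R_v^\psi$. An involution of determinant $-1$ has trace zero by Cayley--Hamilton, so this is a completed local ring of the quadric $a^2+bc=1$. The rings $\Rbar_v$ are $\cO$-flat and equidimensional. Their relative dimension is $2$ at real places, $3+[F_v:\Q_p]$ at $v|p$ \cite[Thm.~3.3.4]{KisPst}, and $3$ at the other places (\cite[Thm.~2.1.6]{Gee11}, \cite[\S2.5]{Kis2}).

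\begin{defn}\label{defn:approx}
Let $\mathfrak a$ be a non-zero proper ideal of $\Zpbar$. A \emph{lift of type $\cS$ modulo $\mathfrak a$} is a lift $\rho:\Gal_{F,\Sigma}\to\GL_2(\Zpbar/\mathfrak a)$ of $\rhobar$, with open kernel and determinant $\psi$, such that $\rho|_{\Gal_{F_v}}$ is the reduction of a $\Zpbar$-point of $\Rbar_v$ for every $v\in\Sigma$ and every $v|\infty$.
\end{defn}

Each $\Rbar_v$ has a $\Zpbar$-point, so $\rhobar$ is a lift of type $\cS$ modulo $\m$.

\subsection{The lower bound for the dimension}

\begin{lem}\label{lem:H0}
Let $\rho$ be a lift of $\rhobar$ to $\Lambda=\cO/\varpi^n$. Then the $\Lambda$-module $H^0(\Gal_F,(\ad^0\rho)^*(1))$ is cyclic. If it is isomorphic to $\Lambda$, then $w=0$ in $\Lambda$. For $\rho=\rhobar$, it is non-zero if and only if $w>1$.
\end{lem}

\begin{proof}
The trace pairing identifies $(\ad^0\rho)^*$ with $M_2(\Lambda)/\Lambda$. On this module we have the quadratic form $\operatorname{disc}X=(\tr X)^2-4\det X$. Over $\Fpbar$, a non-zero invariant $X$ with $\operatorname{disc}X=0$ would have a unique eigenline, and this line would be stable under $\rhobar$. So the form is anisotropic on the residual invariants, even over $\Fpbar$, and these have dimension at most one. Hence the module in the statement is cyclic.

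Suppose that it is free, with generator $X$. Then $\operatorname{disc}X$ is a unit, so $\Lambda[X]$ is an \'etale quadratic $\Lambda$-algebra normalised by the image of $\rho$. Its automorphism group has order two, and $\Gal_F$ acts non-trivially because $\rhobar$ is absolutely irreducible. Let $\Gal_L$ be the kernel of the action. Then $\rhobar\otimes\Fpbar$ is induced from $L$. Since $\Gal_L$ centralises $X$, we have $\eps=1$ in $\Lambda$ on $\Gal_L$. Thus $\#\mu_{p^\infty}(L)$ vanishes in $\Lambda$, and so does its multiple $w$.

Finally, suppose $w>1$, so that $\rhobar\otimes\Fpbar$ is induced from some $L\ni\zeta_p$. Then $\epsbar$ is the reduction of the quadratic character of $L/F$, and the projector onto a $\Gal_L$-stable line along the other one is a non-zero invariant.
\end{proof}

\begin{prop}\label{prop:dim}
We always have $\dim R_\cS^{v_0}\ge1$. If there is a lift of type $\cS$ modulo $w\m$, then $\dim R_\cS\ge1$.
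\end{prop}

\begin{proof}
We start with the tangent--obstruction calculation of \cite[\S4.1]{KisCDM}, carried out with coefficients in $\cO/\varpi^n$. Let $R$ be $R_\cS$ or $R_\cS^{v_0}$, and let $G$ be the corresponding global Galois group. Let $T$ consist of the real places and the places of $\Sigma$, with $v_0$ omitted in the second case. The ring $R^\loc=\widehat\otimes_{v\in T}\Rbar_v$ is equidimensional of dimension $1+3|T|$ \cite[Lem.~3.3]{BLGHT}.

Let $R^\square$ represent tuples $(\rho',(\alpha_v)_{v\in T})$, where $\rho'$ is a lifting of $\rhobar$ to $G$ of determinant $\psi$, each $\alpha_v\in\SL_2$ is residually trivial, and $\alpha_v^{-1}\rho'|_{\Gal_{F_v}}\alpha_v$ is a point of $\Rbar_v$. This is an $R^\loc$-algebra, and a power series ring over $R$ in $3+3|T|$ variables. Write $R^\square=P/I$ with $P=R^\loc[[X_1,\dots,X_g]]$. Then
\begin{equation}\label{eq:height}
\operatorname{ht}I=g-2-\dim R.
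\end{equation}

Let $x:R^\square\to\Lambda=\cO/\varpi^n$ be a point of the form $(\rho,(1))$, and put $M=\ad^0\rho$. Let $C^\bullet$ be the mapping fibre of restriction on continuous cochains, so that
\[
C^i=C^i(G,M)\oplus\bigoplus_{v\in T}C^{i-1}(\Gal_{F_v},M).
\]
There is an exact sequence
\begin{equation}\label{eq:obs}
0\to Z^1(C^\bullet)\to\Der_{R^\loc}(P,\Lambda)\to\Hom_P(I,\Lambda)\to H^2(C^\bullet).
\end{equation}
Indeed, $Z^1(C^\bullet)=\Der_{R^\loc}(R^\square,\Lambda)$. An element $u\in\Hom_P(I,\Lambda)$ gives by pushout a square-zero extension $P_u$ of the $R^\loc$-algebra $R^\square$ by $\Lambda$. Lift the universal $\rho'$ to a continuous map $G\to\GL_2(P_u)$ of determinant $\psi$, and lift the $\alpha_v$ to $\SL_2(P_u)$. The failure of this map to be multiplicative, together with its failure to agree with the $\alpha_v$-conjugates of the local liftings given by $R^\loc\to P_u$, is a $2$-cocycle of $C^\bullet$. Its class is linear in $u$. The class vanishes exactly when $P_u\to R^\square$ has a section over $R^\loc$, that is, when $u$ extends to a derivation of $P$.

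By the local and global Euler characteristic formulas, the Euler characteristic in degrees $0,1,2$ of $(G,M)$ is the sum of those of the $(\Gal_{F_v},M)$ for $v\in T$. The long exact sequence for $C^\bullet$ therefore gives $\len H^2(C^\bullet)-\len H^1(C^\bullet)=h$, where $h$ is the length of the cokernel of
\[
H^2(G,M)\to\bigoplus_{v\in T}H^2(\Gal_{F_v},M).
\]
By Poitou--Tate duality, $h=\len H^0(G,M^*(1))$ if $R=R_\cS$, and $h=0$ if $R=R_\cS^{v_0}$. As $H^0(C^\bullet)=0$, we have $\len Z^1(C^\bullet)=\len H^1(C^\bullet)+3n$. So \eqref{eq:obs} yields
\begin{equation}\label{eq:length}
\len\Hom_P(I,\Lambda)\le(g-3)n+h.
\end{equation}

First take $n=1$. If $R=R_\cS^{v_0}$, then $I$ is generated by $g-3$ elements, and \eqref{eq:height} proves the first assertion. Now let $R=R_\cS$, and suppose that $\dim R=0$. By Lemma~\ref{lem:H0} we have $h\le1$, so $I=(f_1,\dots,f_e)$ with $e=g-2=\operatorname{ht}I$. Ratliff's theorem (\cite{Rat}, \cite[Thm.~5.4.1]{HS}) states that for $e$ elements generating an ideal of height $e$ in a complete equidimensional local ring, the ideal $(f_j)_{j\ne i}:f_i$ lies in the integral closure of $(f_j)_{j\neq i}$. Hence in any relation $\sum a_if_i=0$, all the $a_i$ are integral over $I$.

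Suppose given a lift of type $\cS$ modulo $w\m$. We may assume that $\cO$ was chosen so large that this lift takes values in $\Lambda=\cO/w\varpi=\cO/\varpi^n$, and that the local points in Definition~\ref{defn:approx} are defined over $\cO$. The resulting point $x:P\to\Lambda$ then lifts to $\tilde x:P\to\cO$, and $\tilde x(I)\subset\varpi^n\cO$. Ideals of $\cO$ are integrally closed, so $x(a_i)=0$ for every relation as above. Thus $\Hom_P(I,\Lambda)\cong\Lambda^{g-2}$, and \eqref{eq:length} gives $h\ge n$. By Lemma~\ref{lem:H0}, $w=0$ in $\cO/w\varpi$, which is absurd.
\end{proof}

\section{Special fibres of potentially semistable deformation rings}

From now on $k$ is a finite field of characteristic $p$, $W=W(k)$ and $A=k[[t]]$. A \emph{CNL algebra} is a complete Noetherian local $W$-algebra with residue field $k$.

\subsection{Barsotti--Tate points}\label{subsec:BT}
Let $K/\Q_p(\zeta_p)$ be finite. Let $R_K^\BT$ be the reduced $W$-flat quotient of the lifting ring of the trivial representation $\Gal_K\to\GL_2(k)$ whose $\Qpbar$-points are the Barsotti--Tate liftings of determinant $\eps$. Such a point is \emph{ordinary} if it has an unramified quotient of rank one.

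We use the following theorem of Kisin and Gee. The scheme $\Spec R_K^\BT[1/p]$ is regular of pure dimension $3+[K:\Q_p]$. Its ordinary and non-ordinary loci are open and closed, and each is geometrically connected if it is non-empty. See \cite[Cor.~2.5.16]{Kis1} and \cite[Prop.~2.3]{Gee06} for $p>2$, and \cite[\S\S2.3--2.4]{Kis2} for $p=2$.

We call ``ordinary'' and ``non-ordinary'' the two \emph{types} $\tau$, and write $R_K^\tau$ for the corresponding reduced flat quotients. They are compatible with conjugation and with restriction to finite extensions of $K$, as one checks on $\Qpbar$-points. Every $A$-point of $R_K^\BT$ factors through some $R_K^\tau$.

\begin{defn}
For $v|p$, a representation $\rho:\Gal_{F_v}\to\GL_2(A)$ is \emph{potentially Barsotti--Tate} if $\rho|_{\Gal_K}$ is a point of $R_K^\BT$ for some finite $K/F_v(\zeta_p)$.
\end{defn}

\begin{prop}\label{prop:BT}
Let $v|p$ and $\rho:\Gal_{F_v}\to\GL_2(A)$.
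\begin{enumerate}
\item If $k=\F$ and $\rho$ is a point of $R_v^{\lambda_v,E_v,\psi}$, then $\rho$ is potentially Barsotti--Tate.
\item If $\rho$ is potentially Barsotti--Tate, then any character of an open subgroup of $\Gal_{F_v}$ that occurs in $\rho\otimes\overline{k((t))}$ has finite order on inertia.
\end{enumerate}
\end{prop}

\begin{proof}
(1) By \cite[Cor.~3.2.1]{EGPZ}, the reduced special fibre of $R_v^{\lambda_v,E_v,\psi}$ is a quotient, compatibly with the universal liftings, of an $\cO$-flat potentially semistable lifting ring with all labelled weights $\{0,1\}$ and with determinant $\eps^{-1}$ times a character of finite order. So $\rho$ factors through a quotient $R$ of the latter ring which is an $\cO$-flat domain.

Twist the lifting over $R$ by $\eps$, and restrict it to $\Gal_K$ for a sufficiently large $K$. Every $\Qpbar$-point is then either Barsotti--Tate of determinant $\eps$, or an extension of $1$ by $\eps$. These points are dense in the irreducible scheme $\Spec R$. So either $\rho|_{\Gal_K}$ is a point of $R_K^\BT$, or all its characteristic polynomials are $(X-1)^2$. In the second case $\rho(\Gal_K)$ is abelian and killed by $p$, hence finite. After enlarging $K$ it is trivial, and so is a specialisation of $\eps\oplus1$.

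(2) We may assume that the character is defined on $\Gal_K$ and that $\rho|_{\Gal_K}$ is a point of $R_K^\BT$. Each $\rho|_{\Gal_K}\bmod t^n$ comes from a finite flat group scheme killed by $p$. By \cite[Thm.~A]{Fon}, it is trivial on an upper ramification subgroup that does not depend on $n$. The image of that subgroup in $\Gal_K^{\mathrm{ab}}$ is open in inertia.
\end{proof}

\subsection{Joining characteristic zero to characteristic \texorpdfstring{$p$}{p}}
Fix $m\ge1$, and put
\[
N=2m+1,\qquad \tA=W[[t]]/(t^N-p).
\]
Thus $\tA$ is the integer ring of a $p$-adic field, and $\tA/p=A/t^N$.

A \emph{test ring} is a $t$-adically complete and separated $W[[t]]$-algebra $B$ which is a domain, with $t\ne0$ and $p\in t^NB$. Both $A$ and $\tA$ are test rings, and $B/t^N$ is always an $A/t^N$-algebra. A $B$-point of a CNL algebra $R$ means a continuous $W$-algebra map $\xi:R\to B$. We say that $\xi$ is \emph{near} a point $x:R\to A$ if the two induced maps $R\to B/t^N$ agree.

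\begin{defn}
A \emph{chain} from $y:R\to\tA$ to $x:R\to A$ consists of a diagram of test rings over $W[[t]]$
\[
\tA\longleftarrow B_1\longrightarrow C\longleftarrow B_2\longrightarrow A,
\]
with $C$ the integer ring of a $p$-adic field, and of points $\xi_i:R\to B_i$. We require that $\xi_1$ induces $y$, that $\xi_2$ induces $x$, and that they induce the same $C$-point.
\end{defn}

\begin{lem}\label{lem:chain}
If $R$ is $W$-flat and $R[1/p]$ is regular and connected, there is a chain from any $y$ to any $x$.
\end{lem}

\begin{proof}
The sequence $p,\,p-t^Ns$ is regular in the local ring $R[[t,s]]$, so $p$ is not a zero divisor in $R[[t,s]]/(p-t^Ns)$. Extend $x$ to this ring by $s\mapsto0$, and let $B_2$ be the quotient by a minimal prime contained in $\ker x$. This is a test ring in which $p\ne0$. A closed point of $\Spec B_2[1/p]$ gives the map $B_2\to C$.

The rigid generic fibre of $\Spf R$ is smooth and connected \cite[\S7.3]{dJ}. Hence so is its product with the annulus $|p|\le|t|^N<1$. This product is an increasing union of affinoids. The two points given by $R[[t]]\to\tA$ and $R[[t]]\to C$ therefore lie on a single connected component $U$ of one of these affinoids. Let $B_1$ be the ring of power-bounded functions on $U$. It is a $p$-adically complete domain, as $U$ is smooth and connected. Moreover $p\in t^NB_1$, and some power of $t$ lies in $pB_1$. So $B_1$ is a test ring.
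\end{proof}

The next result is a relative version of \cite[\S2.2]{Tho26}, in which the two points have different characteristics.

\begin{prop}\label{prop:hensel}
Let $P\to R$ be a map of CNL algebras, with $P[1/p]$ regular of pure dimension $D-1$. Let $x:R\to A$ be a point, and let $y:R\to\tA$ be near $x$. Assume that
\begin{enumerate}
\item $t^m$ kills $\widehat\Omega_{R/P}\otimes_{R,x}A$;
\item there is a chain from $y|_P$ to $x|_P$ in which $\xi_1$ and $\xi_2$ are near $x|_P$.
\end{enumerate}
Then an irreducible closed subset of $\Spec R$ that has dimension at least $D$ and contains $\ker y$ also contains $\ker x$.
\end{prop}

\begin{proof}
Write $R=P[[Y_1,\dots,Y_b]]/I$. By (1), the gradients at $x$ of the elements of $I$ span a submodule of $A^b$ containing $t^mA^b$. Choose $f=(f_1,\dots,f_b)$ in $I$ whose gradients form a basis of it. Let $J$ be the Jacobian matrix of $f$ with respect to $Y$, so that $t^mJ(x)^{-1}\in M_b(A)$. Put $P'=P[[Y]]/(f)$.

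We claim that a point $\xi:P\to B$ near $x$, with $B$ a test ring, extends uniquely to $P'$ subject to $Y\equiv x(Y)\bmod t^{m+1}$. For any $Y\in B^b$ satisfying this congruence, the product of $J(Y)$ with a lift of $t^mJ(x)^{-1}$ lies in $t^m(1+tM_b(B))$. Hence $t^mJ(Y)^{-1}\in M_b(B)$. If $f(Y)\equiv0\bmod t^j$ with $j\ge N$, then $Y'=Y-J(Y)^{-1}f(Y)$ satisfies
\[
Y'\equiv Y\bmod t^{j-m},\qquad f(Y')\equiv0\bmod t^{2(j-m)},
\]
and $2(j-m)>j$. Starting from a lift of $x(Y)$ to $tW[[t]]^b$, this iteration converges to a solution. If two solutions agree modulo $t^j$ with $j>m$, Taylor expansion shows that they agree modulo $t^{2j-m}$, and $2j-m>j$. This proves the claim.

By the claim, the chain in (2) extends to a chain for $P'$ from $y$ to $x$. Let $z$ be its $C$-point. At $y$ and at $z$ we have $p\det J\ne0$, so the local rings of $P'$ at $\ker y$ and $\ker z$ are regular of dimension $D-1$. Each of these two primes therefore contains a unique minimal prime of $P'$. Both contain the prime $\ker\xi_1$, so it is the same minimal prime $\mathfrak q$, and $\dim P'/\mathfrak q=D$. As the prime $\ker\xi_2$ is contained in $\ker z$, we get $\mathfrak q\subset\ker\xi_2\subset\ker x$. A subset as in the statement lies in $V(\mathfrak q)$, and equals it by dimension.
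\end{proof}

\section{Approximation by abelian varieties}

\subsection{Approximations with potentially good reduction}
Keep $N$ and $\tA$ as above. By Krasner's lemma and weak approximation, we can choose a totally real field $M$ with $\cO_M\otimes\Z_p\cong\tA$. Let $\dd$ be its different, and $d=[M:\Q]\ge3$. The following construction refines the method of \cite{Tay02}.

\begin{prop}\label{prop:AV}
Let $\rho:\Gal_F\to\GL_2(A)$ have determinant $\epsbar$. Choose a type $\tau_v$ for each $v|p$, and a finite Galois extension $F^{\mathrm{av}}/F$. Then there are a totally real extension $F'/F$ linearly disjoint from $F^{\mathrm{av}}$, an abelian variety $\cA/F'$ of dimension $d$ with an action of $\cO_M$, and a basis of $T_p\cA$, giving $r:\Gal_{F'}\to\GL_2(\tA)$, such that:
\begin{enumerate}
\item $\det r=\eps$ and $r\equiv\rho\bmod t^N$;
\item $\cA$ has potentially good reduction everywhere, and above $v|p$ this reduction is ordinary or supersingular according as $\tau_v$ is ordinary or not;
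\item for each complex conjugation $c\in\Gal_{F'}$, the matrices $r(c)$ and $\rho(c)$ have primitive eigenvectors of eigenvalue $-1$ that agree modulo $t^N$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{The moduli space.} Choose an odd prime $\ell\ne p$, and put
\[
V=(\rho\bmod t^N)\times\bigl(\cO_M\otimes(\mu_\ell\oplus\Z/\ell)\bigr).
\]
This is free of rank two over $\cO_M/p\ell$. Fix an isomorphism $\wedge^2V\cong\dd^{-1}\otimes\mu_{p\ell}$. Let $X/F$ classify abelian varieties $\cA$ of dimension $d$ with an action of $\cO_M$, an $\cO_M$-linear principal polarisation, and a symplectic isomorphism $V\cong\cA[p\ell]$. It is a twisted form of a Hilbert modular variety of full level $p\ell$. So it is a fine moduli space, smooth and geometrically connected of dimension $d$ \cite{Rap}.

\emph{Real points.} For real $v$, choose a primitive $e_v\in A^2$ with $\rho(c_v)e_v=-e_v$. Let $\Omega_v\subset X(F_v)$ be the open set on which the image of $e_v$ in $\cA[p]$ lifts to a $(-1)$-eigenvector in $T_p\cA$. We check that it is non-empty. The module $V$ has a basis $e_1,e_2$, with $e_v$ as the $p$-part of $e_1$, such that $c_ve_1=-e_1$ and $c_ve_2=e_2+\beta e_1$. For $b\in\dd^{-1}$, the torus
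\[
(M\otimes\C)/\bigl(i\dd^{-1}+\cO_M(1+ib/2)\bigr)
\]
is defined over $\R$, and is principally polarised by the Hermitian form $\operatorname{Tr}(z\overline{z'})$. Identify its $p\ell$-torsion with the lattice modulo $p\ell$. Choose a generator $\delta$ of $\dd^{-1}/p\ell$ for which $e_1\mapsto i\delta$, $e_2\mapsto1+ib/2$ is symplectic; this condition does not involve $b$. Taking $b\equiv-\beta\delta$ makes the map equivariant, and gives a point of $\Omega_v$.

\emph{A hypersurface avoiding the cusp.} Let $\cA_d^*\subset\PP^s_\Z$ be the minimal compactification of the coarse moduli space of principally polarised abelian varieties. Its strata are the coarse spaces in dimensions $0,\dots,d$, and a semistable abelian variety reduces to the point given by the abelian part of its special fibre \cite[Thm.~V.2.3]{FC}. The stratum for dimension $0$ is a section $\infty$, which we may take to be $(1:0:\dots:0)$. Let $\pi:X\to\PP^s_F$ be the natural quasi-finite map. For a point of $X$, the toric rank of a semistable reduction is $0$ or $d$, since $M$ acts on the rational character group. Consequently, if $f$ is a form over $\Z$ with $f(1,0,\dots,0)=1$, every algebraic point of $X$ at which $f\circ\pi$ vanishes has potentially good reduction everywhere.

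For $\tau$ imaginary quadratic, $(M\otimes\C)/(\dd^{-1}+\cO_M\tau)$ is isogenous to a power of a CM elliptic curve. Taking $p$ split, respectively inert, in $\Q(\tau)$ gives points $P_1,P_2\in X(\overline F)$ with potentially good reduction everywhere, ordinary, respectively supersingular, above $p$. The closure $Y\subset\PP_\Z^s$ of their images is disjoint from $\infty$. For each real $v$, choose a path in $\Omega_v\smallsetminus\pi^{-1}(Y)$ and lift its image to a path in $\R^{s+1}\smallsetminus0$, with end points $a_v,b_v$. Arrange that all these end points are distinct in $\PP^s(\R)$.

Let $\cL$ be the lattice of integral forms of a fixed large degree vanishing on $Y$. For large degree:
\begin{itemize}
\item $\cL\otimes\Q$ defines an immersion of $\PP^s_\Q\smallsetminus Y$;
\item some $f\in\cL$ has $f(\infty)=1$, by Serre vanishing;
\item some $h\in\cL\otimes\R$ has $h(\infty)=0$ and $h(a_v)>0>h(b_v)$ for all $v$.
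\end{itemize}
So in the affine hyperplane $f(\infty)=1$ of $\cL\otimes\R$, the region where $f(a_v)>0>f(b_v)$ for all $v$ contains arbitrarily large balls. Its lattice points are thus Zariski dense in the hyperplane. By Bertini's theorems \cite[Thm.~6.3]{Jou}, we can choose such a lattice point $f$ for which
\[
X'=\{f\circ\pi=0\}\smallsetminus\pi^{-1}(Y)
\]
is smooth and geometrically irreducible.

\emph{A global point.} By the intermediate value theorem, $X'(F_v)$ meets $\Omega_v$ for each real $v$. The points $P_i$ lie in the Zariski closure of $X'$, because $\pi^{-1}(Y)$ is finite and the hypersurface has pure dimension $d-1>0$. So for $v|p$ and a large finite Galois extension $L_v/F_v$, the points of $X'(L_v)$ with the reduction required in (2) form a non-empty Galois-stable open set. Moret-Bailly's theorem, in the form \cite[Prop.~3.1.1]{BLGGT}, gives a totally real $F'/F$ linearly disjoint from $F^{\mathrm{av}}$ and a point of $X'(F')$ lying in these open sets at all places above $p$ and $\infty$. This point has the required properties.
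\end{proof}

\section{Finiteness of global deformation rings}

\subsection{Representations over \texorpdfstring{$k[[t]]$}{k[[t]]}}\label{subsec:setup}

\begin{thm}\label{thm:charp}
Let $\rho:\Gal_F\to\GL_2(A)$ be continuous and unramified at almost all places. Assume that its reduction $\rhobar$ is absolutely irreducible, that $\det\rho$ is $k^\times$-valued and totally odd, and that $\rho$ is potentially Barsotti--Tate at every $v|p$. Then $\rho$ has finite image.
\end{thm}

The proof occupies this subsection and the next two. Suppose that the image is infinite.

We may assume that $\det\rho=\epsbar$. Indeed, if $p=2$ then $\epsbar/\det\rho$ is a square. If $p>2$, the obstruction to its being the square of an $\Fpbar^\times$-valued character is a class in $\operatorname{Br}(F)[2]$ that is trivial at the real places. This class is killed by a totally real quadratic extension linearly disjoint from the field cut out by $\rhobar$, and we can then twist. We also enlarge $k$ to contain the eigenvalues of all elements of the image of $\rhobar$.

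At $v\nmid p$, inertia has finite image under $\rho$. To see this, note that an open subgroup of inertia acts through $\Z_p(1)$. The image of a generator is conjugate to a higher power of itself, so it is quasi-unipotent, and in characteristic $p$ it has finite order.

The identity component of the Zariski closure of the image of $\rho$ is a non-trivial reductive subgroup of $\SL_2$. If it were a torus, an open subgroup would act by two characters. These would have finite order on all inertia groups by Proposition~\ref{prop:BT}(2), hence finite order by class field theory. So the identity component is $\SL_2$. Let $\Gamma$ be the second derived subgroup of $\ker\rhobar$. Then $\rho(\Gamma)$ is Zariski dense in $\SL_2$, and there is $\kappa\ge1$ with
\begin{equation}\label{eq:span}
t^\kappa M_2(A)\subset A[\rho(\Gamma)].
\end{equation}
Fix $m=4\kappa$ and $N=2m+1$ for the rest of the proof.

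Call a finite extension of $F$ \emph{admissible} if it is totally real and linearly disjoint from the field cut out by $\rho\bmod t^{\kappa+1}$. By Nakayama's lemma, \eqref{eq:span} holds over any admissible extension \emph{with the same $\kappa$}. There are admissible extensions with any prescribed Galois completions at finitely many finite places \cite[Lem.~4.1.2]{CHT}.

We make two rounds of such extensions. First, extend $F$ so that its degree is even, $\rho$ is unramified outside $p$, and each $\rho|_{\Gal_{F_v}}$ with $v|p$ is a point of some $R_{F_v}^{\tau_v}$. Apply Proposition~\ref{prop:AV} with these types, and extend again so that $\cA$ has good reduction everywhere. Call the resulting field $F_1$, and give each of its places above $p$ the type of the place below it. Then $\rho$ and $r$ define points $x_p$ and $y_p$ of
\[
R_p=\widehat\bigotimes_{v|p}R_{F_{1,v}}^{\tau_v}.
\]
By \S\ref{subsec:BT}, this ring is flat, with regular connected generic fibre. Using Lemma~\ref{lem:chain}, fix a chain $(B_i,\xi_i)$ from $y_p$ to $x_p$. By continuity, $\xi_i\bmod t^N$ factors through a finite quotient of $R_p$. So for each $v|p$ there is an open normal subgroup $U_v\subset\Gal_{F_{1,v}}$ on which the liftings over $B_1$ and $B_2$ are both trivial modulo $t^N$. Then $\rho$ is also trivial modulo $t^N$ on $U_v$.

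Second, choose an admissible extension of $F_1$, denoted $F$ from now on, such that:
\begin{itemize}
\item each decomposition group of $F$ above $v|p$ lies in a $\Gal_{F_1}$-conjugate of $U_v$;
\item $\cA$ is modular over $F$.
\end{itemize}
The first condition persists under extension. For the second we use \cite[Thm.~5.4.1]{BLGGT}: a regular, irreducible, totally odd polarised compatible system becomes automorphic over a totally real extension linearly disjoint from any given one. The system attached to $\cA$ has weights $\{-1,0\}$ and cyclotomic determinant. It is absolutely irreducible by Faltings' theorem. Indeed, the semisimple algebra of $M$-linear endomorphisms of $\cA$ commutes with a complex conjugation on $H_1$, so it is $M$ or $M\times M$. The latter would give an isogeny factor on whose $H_1$ complex conjugation is scalar, which is impossible. The resulting Hilbert modular form has parallel weight two and trivial central character, and it has level one by local--global compatibility.

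\subsection{Taylor--Wiles places}\label{subsec:TW}
The projective image of $\rhobar|_{\Gal_{F(\zeta_p)}}$ contains a non-trivial element of order prime to $p$. Otherwise this semisimple representation would be scalar, and the image of $\rhobar$ would be abelian. Such an element has distinct eigenvalues. So we can choose a place $v_1\nmid p$, split in $F(\zeta_p)$, at which $\rhobar(\Frob_{v_1})$ has distinct eigenvalues.

Let $S$ be a finite set of finite places, containing $v_1$ and the places above $p$, such that $\cO_{F,S}$ has trivial class group. Let $T=S\cup\{v|\infty\}$. Put
\[
V=\ad\rho(1)\otimes_Ak((t))/A,
\]
and let $\cZ\subset H^1(\Gal_{F,S},V)$ be the image of the cohomology of the scalar matrices. It is a quotient of $H^1(\Gal_{F,S},\mu_p)\otimes k((t))/A$, so Kummer theory gives
\begin{equation}\label{eq:Z}
\dim_k\cZ[t]\le|T|-1+\dim_{\F_p}\mu_p(F).
\end{equation}

\begin{prop}\label{prop:TW}
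There are an integer $q$ and, for each $n\ge1$, a set $Q_n$ of $q$ finite places outside $S$, such that:
\begin{enumerate}
\item each $v\in Q_n$ splits completely in $F(\zeta_{p^n},(\cO_{F,S}^\times)^{1/p^n})$, and $\rhobar(\Frob_v)$ has distinct eigenvalues;
\item if $z\in H^1(\Gal_{F,S},V)[t^{m+1}]$ is trivial at every $v\in Q_n$, then $t^mz\in\cZ$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $H\subset\Gal_{F,S}$ be the subgroup fixing all the fields in (1), and put $H_0=H\cap\ker\rhobar$. The union of these fields is metabelian over $F$, so $\rho(H_0)\supset\rho(\Gamma)$. It is pro-$p$ over $F(\zeta_p)$, so there is $\sigma_0\in H$ for which $\rhobar(\sigma_0)$ has distinct eigenvalues. Choosing $\zeta_p$, identify $V$ with $M_2(k((t))/A)$.

Let $z$ be a cocycle, and put $\partial(h)=z(h)\rho(h)$ for $h\in H$. We claim that if $\tr\partial$ vanishes on $\sigma_0H_0$, then the class of $t^mz$ lies in $\cZ$. Extend $\partial$ and $\rho$ linearly to the group ring $A[H]$, so that
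\[
\partial(uu')=\partial(u)\rho(u')+\rho(u)\partial(u').
\]
If $u\in A[H_0]$ and $\rho(u)=0$, then $\tr(\rho(\sigma_0u')\partial(u))=\tr\partial(\sigma_0u'u)=0$ for all $u'\in A[H_0]$. By \eqref{eq:span}, $t^\kappa\partial(u)=0$. So $t^\kappa\partial$ descends to a derivation $\partial'$ of the order $\mathcal R=\rho(A[H_0])\subset M_2(A)$.

For $i=1,2$, the matrices $a_i=t^\kappa E_{i1}$ and $b_i=t^\kappa E_{1i}$ lie in $\mathcal R$. They satisfy $\sum a_ib_i=t^{2\kappa}$, and $\sum ua_i\otimes b_i=\sum a_i\otimes b_iu$ in the torsion-free module $\mathcal R\otimes_A\mathcal R$ for all $u\in\mathcal R$. Applying $\partial'\otimes1$ and multiplying gives
\[
t^{2\kappa}\partial'(u)=\mu u-u\mu,\qquad \mu=\textstyle\sum\partial'(a_i)b_i.
\]
Hence $t^{3\kappa}z$ is cohomologous to a cocycle $z'$ that vanishes on $H_0$. As $H_0$ is normal, $z'$ takes values in $V^{H_0}$. By \eqref{eq:span}, $t^\kappa V^{H_0}$ consists of scalars. Since $m=4\kappa$, the claim follows.

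The group $H^1(\Gal_{F,S},V)[t^{m+1}]$ is finite. Let $q$ be the number of its elements $z$ with $t^mz\notin\cZ$. For each of them, the claim gives $\sigma\in\sigma_0H_0$ with $\tr(z(\sigma)\rho(\sigma))\ne0$. This expression is locally constant in $\sigma$. By Chebotarev's theorem, infinitely many places $v$ satisfy (1) and have $\tr(z(\Frob_v)\rho(\Frob_v))\ne0$. At such a place $z$ is not a coboundary. Choose a different such place for each $z$.
\end{proof}

For $v\in T$ we use the following rings of liftings of $\rhobar|_{\Gal_{F_v}}$ with determinant $\eps$: the ring $R_{F_v}^\BT$ if $v|p$, the full lifting ring if $v=v_1$ or $v$ is real, and the unramified lifting ring otherwise. Their generic fibres are regular. At $v_1$ this holds because every lifting is a sum of two characters, so that the ring is a power series ring over the group ring of a finite cyclic group. Their completed tensor product $R^\loc$ thus has regular generic fibre of pure dimension $3|T|$.

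Let $R_n^\circ$ represent the deformations of $\rhobar$ to $\Gal_{F,S\cup Q_n}$ satisfying these local conditions. \emph{The global determinant is not fixed.} Let $R_n$ represent liftings $\rho'$ of this kind together with residually trivial matrices $\alpha_v\in\GL_2$ for $v\in T$. It is a power series ring over $R_n^\circ$ in $3+4|T|$ variables, and an $R^\loc$-algebra by means of the $\alpha_v^{-1}\rho'|_{\Gal_{F_v}}\alpha_v$. The tuples $(\rho,(1))$ and $(r,(1))$ give points $x_n:R_n\to A$ and $y_n:R_n\to\tA$, and $y_n$ is near $x_n$. Put
\[
\Omega_n=\widehat\Omega_{R_n/R^\loc}\otimes_{R_n,x_n}A,\qquad g=2q+|T|+3.
\]

\begin{lem}\label{lem:cot}
The dimension of $\Omega_n/t\Omega_n$ is bounded independently of $n$, and $\dim_kt^m\Omega_n/t^{m+1}\Omega_n\le g$.
\end{lem}

\begin{proof}
The module $\Hom_A(\Omega_n,A/t^j)$ consists of the tuples $(z,(a_v)_{v\in T})$, where $z$ is a cocycle of $\Gal_{F,S\cup Q_n}$ with values in $\ad\rho/t^j$, and its restriction at $v$ is the coboundary of $a_v$. The Tate dual of $\ad\rho/t^j$ is $V[t^j]$. Write $\Sel(-)$ for the classes in $H^1(\Gal_{F,S},-)$ that are trivial at $Q_n$. For $v\in Q_n$ we have $H^0(\Gal_{F_v},V)\cong(k((t))/A)^2$. The Greenberg--Wiles formula therefore gives
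\[
\len\Omega_n/t^j=(4+2q)j+\len\Sel(V[t^j])-\len V_0[t^j],
\]
where $V_0=H^0(\Gal_F,V)$. Since the local invariants at $Q_n$ are divisible, there is an exact sequence
\[
0\to V_0/t^j\to\Sel(V[t^j])\to\Sel(V)[t^j]\to0.
\]
If $h$ denotes the corank of $V_0$, we obtain
\[
\len\Omega_n/t^j=(4+2q-h)j+\len\Sel(V)[t^j].
\]
Taking $j=1$ proves the first assertion. By Proposition~\ref{prop:TW}(2), multiplication by $t^m$ embeds $\Sel(V)[t^{m+1}]/\Sel(V)[t^m]$ in $\cZ[t]$. The scalar matrices show that $h\ge\dim\mu_p(F)$. Now compare $j=m$ with $j=m+1$, and use \eqref{eq:Z}.
\end{proof}

\subsection{Patching}
Let $\mathbf G$ be the adjoint group of the quaternion algebra over $F$ ramified exactly at the real places. Let $U=\prod U'_v\subset\mathbf G(\mathbf A_F^\infty)$, where $U'_v=\PGL_2(\cO_{F_v})$ for $v\ne v_1$, and $U'_{v_1}$ is a torsion-free open subgroup of $\PGL_2(\cO_{F_{v_1}})$. The groups $\mathbf G(F)\cap\gamma U\gamma^{-1}$ are finite and torsion-free, hence trivial.

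Put $\Delta_n=\prod_{v\in Q_n}k(v)^\times/p^n\cong(\Z/p^n)^q$, where $k(v)$ is the residue field. Let $U_0(Q_n)\subset U$ be the subgroup of Iwahori level at $Q_n$. Let $U_1(Q_n)$ be the kernel of the map $U_0(Q_n)\to\Delta_n$ given by the ratio of the diagonal entries. Choose an eigenvalue of $\rhobar(\Frob_v)$ for each $v\in Q_n$. Let $H_n$ be the localisation of the space of $W$-valued functions on $\mathbf G(F)\backslash\mathbf G(\mathbf A_F^\infty)/U_1(Q_n)$ at the maximal ideal of the Hecke algebra given by $\rhobar$ and these eigenvalues.

We recall the standard properties of $H_n$; see \cite[\S\S1--2]{Tay06} and \cite[\S7]{KW}, and \cite[Thm.~4.3]{KisPst} for the places above $p$. They use only the absolute irreducibility of $\rhobar$, the triviality of the stabilisers, and Proposition~\ref{prop:TW}(1).
\begin{itemize}
\item $H_n$ is free over $W[\Delta_n]$, of rank independent of $n$.
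\item Its Hecke algebra carries a deformation $\rho_n^{\mathrm{mod}}$ of $\rhobar$ to $\Gal_{F,S\cup Q_n}$, of determinant $\eps$, satisfying our local conditions at $T$.
\item At $v\in Q_n$, the deformation $\rho_n^{\mathrm{mod}}$ is a sum of two characters. On inertia they are given by the diamond operators and their inverses.
\end{itemize}

The $S$-class group is trivial, and the $S$-units die in $\Delta_n$. So class field theory gives a character $\theta_n:\Gal_{F,S\cup Q_n}\to\Delta_n$ that is trivial on the decomposition groups at $T$ and is the tautological map on inertia at $Q_n$. Let $R_n^\circ$ act on
\[
\cM_n^\circ=H_n\otimes_WW[\Delta_n]
\]
through $\rho_n^{\mathrm{mod}}\otimes\theta_n$, and put $\cM_n=\cM_n^\circ\otimes_{R_n^\circ}R_n$.

At $v\in Q_n$ the universal deformation is also a sum of two characters. Evaluating them on generators of tame inertia gives a map $S^\circ=W[[\Z_p^{2q}]]\to R_n^\circ$. The group $\Z_p^{2q}$ acts on $\cM_n^\circ$ through the map $(a,b)\mapsto(a-b,a+b)$ to $\Delta_n\times\Delta_n$. The kernel of this map lies in $p^{n-1}\Z_p^{2q}$. Its image has index $1$ if $p>2$, and index $2^q$ if $p=2$. So $\cM_n^\circ$ is free of a fixed rank $\nu$ over $S^\circ/\mathfrak a_n$, for ideals $\mathfrak a_n$ tending to zero. Adjoining the $3+4|T|$ framing variables to $S^\circ$ gives a regular local ring $S_\infty$ mapping to $R_n$, of dimension
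\[
D=2q+4|T|+4=1+3|T|+g.
\]

Since $r$ is modular of level one, $\cM_n\otimes_{y_n}\tA$ has positive rank. On the other hand, choose $\gamma\in\Gal_F$ with $\tr\rho(\gamma)\notin k$, and put $a=\tr\rho(\gamma)-\tr\rhobar(\gamma)$. This non-zero element lies in $x_n(\m_{R_n^\circ})$. The point $x_n$ kills $\m_{S^\circ}$, and $\cM_n^\circ/\m_{S^\circ}$ has length $\nu$. Hence $a^\nu$ kills $\cM_n\otimes_{x_n}A$ for every $n$.

By Lemma~\ref{lem:cot}, all the $R_n$ are quotients of one power series ring $\cP$ over $R^\loc$. Choose such presentations, lifts $S_\infty\to\cP$, and bases of the $\cM_n$ over $S_\infty/\mathfrak a_n$. Modulo any fixed power of the maximal ideals, there are finitely many possibilities for the kernel of $\cP\to R_n$, the map $S_\infty\to\cP$, the matrices by which $\cP$ acts, and the points $x_n,y_n$. Pass to a subsequence along which all these data converge. In the limit we obtain a quotient $R_\infty$ of $\cP$, a map $S_\infty\to R_\infty$, an $R_\infty$-module $\cM_\infty$ that is free of rank $\nu$ over $S_\infty$, and points $x:R_\infty\to A$ and $y:R_\infty\to\tA$ with $y$ near $x$.

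For each $j$, the modules $\cM_\infty\otimes_y\tA/t^j$, $\cM_\infty\otimes_xA/t^j$ and $\widehat\Omega_{R_\infty/R^\loc}\otimes_xA/t^j$ agree with their counterparts at level $n$ for large $n$. It follows that
\begin{equation}\label{eq:supp}
\ker y\in\operatorname{Supp}\cM_\infty,\qquad\ker x\notin\operatorname{Supp}\cM_\infty.
\end{equation}
It also follows, by Lemma~\ref{lem:cot}, that $t^m(\widehat\Omega_{R_\infty/R^\loc}\otimes_xA)$ is generated by $g$ elements. By Nakayama's lemma we can take these to be $t^m\,dX_1,\dots,t^m\,dX_g$ with $X_i\in\m_{R_\infty}$. Then the map
\[
P=R^\loc[[X_1,\dots,X_g]]\to R_\infty
\]
satisfies condition (1) of Proposition~\ref{prop:hensel}, and $P[1/p]$ is regular of pure dimension $D-1$. It remains to check condition (2).

\begin{lem}\label{lem:near}
There is a chain from $y|_P$ to $x|_P$ whose two points are near $x|_P$.
\end{lem}

\begin{proof}
Recall the ring $R_p$ and the chain $(B_i,\xi_i)$ of \S\ref{subsec:setup}. We construct a map $\phi:P\to R_p[[Z_1,\dots,Z_e]]$ and extensions $x',y'$ of $x_p,y_p$ to its target, such that
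\[
x'\phi=x|_P,\qquad y'\phi=y|_P,\qquad x'(Z_j)\equiv y'(Z_j)\bmod t^N.
\]
We do this one factor of $P$ at a time, introducing new variables for each.
\begin{itemize}
\item Let $u|p$ be a place of $F$, above the place $v$ of $F_1$. Choose $\gamma\in\Gal_{F_1}$ with $\gamma^{-1}\Gal_{F_u}\gamma\subset U_v$. Use the lifting $\sigma\mapsto h\rho_v(\gamma^{-1}\sigma\gamma)h^{-1}$, where $\rho_v$ is the universal lifting over $R_{F_{1,v}}^{\tau_v}$ and $h$ is the universal matrix lifting $\rhobar(\gamma)$. Put $x'(h)=\rho(\gamma)$ and $y'(h)=r(\gamma)$.
\item At the other places of $S$, use the universal unramified lifting of determinant $\eps$. It is defined over a power series ring, and specialises to $\rho$ and to $r$.
\item At a real place, use $c\mapsto h\left(\begin{smallmatrix}-1&\beta\\0&1\end{smallmatrix}\right)h^{-1}$, with $h$ and $\beta$ variable. By Proposition~\ref{prop:AV}(3), $\rho(c)$ and $r(c)$ have this form for values of $(h,\beta)$ that agree modulo $t^N$.
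\item Send each $X_i$ to a new variable.
\end{itemize}

Let $B_i'$ be the $t$-adic completion of $B_i[Z_1',\dots,Z_e']$. It is a test ring, being contained in the domain $B_i[[Z']]$. Choose lifts $z_j\in tW[[t]]$ of the $x'(Z_j)$, and extend $\xi_i$ by $Z_j\mapsto z_j+t^NZ_j'$. Extend $B_1\to\tA$ by $Z_j'\mapsto(y'(Z_j)-z_j)/t^N$, and extend the other three maps of the chain by $Z_j'\mapsto0$. Composing with $\phi$ gives a chain from $y|_P$ to $x|_P$.

Its points are near $x|_P$. At $u|p$, the two liftings and $\rho|_{\Gal_{F_u}}$ are all trivial modulo $t^N$, by the choice of $U_v$. On the other factors $\phi$ takes values in $W[[Z]]$, and each $Z_j$ is sent to $x'(Z_j)$ modulo $t^N$.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{thm:charp}]
The finite $R_\infty$-module $\cM_\infty$ has depth at least $D$, so every irreducible component of its support has dimension at least $D$. By \eqref{eq:supp}, one of these components contains $\ker y$. By Proposition~\ref{prop:hensel} and Lemma~\ref{lem:near}, it contains $\ker x$. This contradicts \eqref{eq:supp}.
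\end{proof}

\subsection{The main theorem}
We return to the notation of Section~2.

\begin{thm}\label{thm:main}
Let $\rhobar$ be absolutely irreducible, let $\rhobar$ and $\psi$ be totally odd, and let $\cS$ be a global deformation problem.
\begin{enumerate}
\item $R_\cS$ is a finite $\cO$-algebra.
\item $R_\cS$ has positive $\cO$-rank if and only if there is a lift of type $\cS$ modulo $w\m$. This is always so if $H^0(\Gal_F,(\ad^0\rhobar)^*(1))=0$.
\item For every finite place $v_0\nmid p$, the ring $R_\cS^{v_0}$ is a finite $\cO$-algebra of positive rank.
\end{enumerate}
\end{thm}

\begin{proof}
Let $R$ be $R_\cS$ or $R_\cS^{v_0}$. If $R$ is not finite over $\cO$, then $R/\varpi$ has a quotient that is a one-dimensional domain. Its normalisation has the form $A=k[[t]]$, and we may enlarge $\cO$ so that $k=\F$. Since $R$ is topologically generated by traces, the resulting representation $\rho$ has a trace outside $k$, and hence has infinite image. It is potentially Barsotti--Tate above $p$ by Proposition~\ref{prop:BT}(1), and its determinant is $\det\rhobar$. This contradicts Theorem~\ref{thm:charp}. So $R$ is finite over $\cO$.

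A finite $\cO$-algebra has positive rank if and only if it has dimension one, if and only if it has a $\Zpbar$-point. Proposition~\ref{prop:dim} therefore gives (3) and the ``if'' direction of (2). Conversely, a lift of type $\cS$ can be reduced modulo $w\m$. Finally, if the $H^0$ vanishes, then $w=1$ by Lemma~\ref{lem:H0}, and $\rhobar$ itself is a lift of type $\cS$ modulo $w\m$.
\end{proof}

\end{document}
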